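\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{condition}{Condition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}

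\begin{document}
\title{\bf Observability of Stochastic Hyperbolic Equations under the Geometric Control Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that a hyperbolic equation with a nondegenerate multiplicative noise in the displacement is observable from an open set whenever the free wave equation is, and in the same time. In particular, the geometric control condition suffices. The potential may be any bounded adapted process. Without noise this statement is known to be false, even for smooth potentials. For deterministic coefficients and a Lipschitz noise coefficient, observability also holds along almost every Brownian path, for all initial data at once. As a consequence, the geometric control condition implies observability of a deterministic wave equation with any bounded potential, after a generic perturbation that depends on time only. The main tool is a unique continuation theorem across arbitrary time-like surfaces, obtained from a Carleman estimate for hyperbolic operators with a large potential.
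\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification.} Primary 93B07; Secondary 35B60, 35L05, 60H15.

\medskip
\noindent{\bf Key Words.} Stochastic hyperbolic equation, observability estimate, geometric control condition, unique continuation, Carleman estimate.

\section{Introduction and main results}

Fix $T>0$. Let $B$ be a one-dimensional standard Brownian motion on a complete probability space $(\Omega,\mathcal F,\Pb)$, and let $\F=\{\mathcal F_t\}_{t\ge0}$ be its augmented natural filtration. A subscript $\F$ on a function space indicates that its elements are adapted processes.

Let $G\subset\R^n$ be a bounded domain with $C^2$ boundary, and put $Q=(0,T)\times G$ and $\Sigma=(0,T)\times\partial G$. Given a symmetric positive definite matrix $(b^{ij})\in C^2(\overline G;\R^{n\times n})$, write
$$
\cL u=\sum_{i,j=1}^n(b^{ij}u_{x_i})_{x_j},\qquad X=L^2(G)\times H^{-1}(G),\qquad X_1=H_0^1(G)\times L^2(G).
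$$
We denote by $\dist$ the distance defined by curves in $G$ and the Riemannian metric $(b^{ij})^{-1}$. We study the equation
\begin{equation}\label{eq}
\begin{cases}
dy_t-\cL y\,dt=(b_1y+f)\,dt+(b_2y+g)\,dB(t)&\text{in }Q,\\
y=0&\text{on }\Sigma,\\
y(0)=y_0,\quad y_t(0)=y_1&\text{in }G,
\end{cases}
\end{equation}
where $(y_0,y_1)\in X$, $b_1,b_2\in L^\infty_\F(0,T;L^\infty(G))$ and $f,g\in L^2_\F(0,T;L^2(G))$. It has a unique solution with $Z=(y,y_t)\in L^2_\F(\Omega;C([0,T];X))$.

Let $G_0\subset G$ be open and nonempty. Our aim is to decide when the internal observability estimate
\begin{equation}\label{obs}
|(y_0,y_1)|_X\le C\Big(|y|_{L^2_\F(0,T;L^2(G_0))}+|(f,g)|_{(L^2_\F(0,T;L^2(G)))^2}\Big)
\end{equation}
holds. The natural benchmark is the estimate
\begin{equation}\label{free}
|(w(0),w_t(0))|_X\le C|w|_{L^2((0,T)\times G_0)}
\end{equation}
for solutions of the free equation $w_{tt}=\cL w$, $w|_\Sigma=0$. Let $T_*\in[0,\infty]$ be the infimum of the times for which \eqref{free} holds.

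The estimate \eqref{free} is governed by the geometric control condition (GCC) of Bardos, Lebeau and Rauch \cite{BLR}. Suppose that $G_0=\widetilde G_0\cap G$ with $\widetilde G_0$ relatively open in $\overline G$, and that all generalized geodesics enter $\widetilde G_0$ within a time $T_{\rm GCC}$. Then $T_*\le T_{\rm GCC}$. For our regularity assumptions this is proved in \cite{BDL}; the estimate there is stated for the velocity of finite energy solutions, and one applies it to a time primitive of $w$.

Observability of \eqref{eq} has been studied by global Carleman estimates. Boundary and internal estimates in the energy space are due to Zhang \cite{Zh} and L\"u \cite{Lu}. Fu, Liu, L\"u and Zhang \cite{FLLZ} proved \eqref{obs}, with an explicit constant, under three assumptions: there is a suitable convex function without critical points, $G_0$ is a neighborhood of the associated part of $\partial G$, and $T$ exceeds a large threshold. They pointed out that their threshold is not sharp, and that it was unclear how to bring the microlocal theory to the stochastic setting. A similar question for controllability is raised in \cite{LZ}.

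The obstacle is unique continuation. The theorems of Tataru \cite{Ta} and Robbiano--Zuily \cite{RZ} require coefficients that are analytic in time, and they fail for smooth potentials \cite{AB}. Recently Liao, L\"u and Zhang \cite{LLZ} constructed, for each $n\ge2$, a pair $(G,G_0)$ satisfying GCC and a smooth real potential $b_1(t,x)$ admitting a nonzero wave that vanishes on $\R\times G_0$. Thus GCC does not imply \eqref{obs} when $b_2=0$, however large $T$ is.

For stochastic equations, local uniqueness under a geometric condition on the surface is proved in \cite{LY}. The closest result to ours is that of Liao and L\"u \cite{LL}. They discovered that a nondegenerate noise in the \emph{velocity}, $b\,y_t\,dB$, restores unique continuation across characteristic surfaces and from unbounded cones. Their mechanism is the positivity of the It\^o correction in a Carleman estimate. For the noise $b_2y\,dB$ in \eqref{eq} this correction is of lower order, and a different mechanism is needed.

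We shall assume one of the following two nondegeneracy conditions.

\begin{condition}\label{c1}
For some $M\ge1$, almost surely, $|b_1|\le M$, $1/M\le b_2\le M$, and $b_2$ is Lipschitz on $\overline Q$ with constant at most $M$.
\end{condition}

\begin{condition}\label{c2}
The coefficients $b_1,b_2\in L^\infty(Q)$ are deterministic, and $b_2\ne0$ a.e.\ in $Q$.
\end{condition}

Our first result shows that the geometry and the time needed for \eqref{obs} are then those of the free equation.

\begin{theorem}\label{t1}
{\rm(i)} Assume Condition \ref{c1} or Condition \ref{c2}. If \eqref{free} holds, then so does \eqref{obs}, with the same $G_0$ and $T$. In particular, \eqref{obs} holds under GCC for every $T>T_{\rm GCC}$. Under Condition \ref{c1}, the constant depends only on $G,G_0,T,(b^{ij})$ and $M$.

{\rm(ii)} If \eqref{obs} holds for some bounded adapted $b_1,b_2$, then $T\ge T_*$.
\end{theorem}

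If $b_2$ is Lipschitz, then \eqref{eq} with $f=g=0$ can be solved for each continuous path of $B$ and all initial data simultaneously (see Section \ref{s5}). One may therefore ask whether the expectation in \eqref{obs} can be removed.

\begin{theorem}\label{t2}
Assume that Condition \ref{c2} holds, $b_2$ is Lipschitz on $\overline Q$, $f=g=0$ and $T>T_*$. Then for almost every $\omega\in\Omega$ there is $C(\omega)<\infty$ such that
$$
|(y_0,y_1)|_X\le C(\omega)\,|y(\omega)|_{L^2((0,T)\times G_0)},\qquad\forall\,(y_0,y_1)\in X.
$$
\end{theorem}

This has a purely deterministic consequence.

\begin{corollary}\label{cor}
Let $T>T_*$ and $V\in L^\infty(Q)$. The functions $h\in C^\infty([0,T])$ for which \eqref{free} holds for all Dirichlet solutions of $w_{tt}-\cL w=(V(t,x)+h(t))w$ form an open dense subset of $C^\infty([0,T])$.
\end{corollary}

These results rest on a converse to finite speed of propagation. Let $\supp y$ be the complement in $[0,T)\times G$ of the largest relatively open set on which $y=0$ a.s.

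\begin{theorem}\label{t3}
Assume Condition \ref{c1} or Condition \ref{c2}. Let $f=g=0$ and $S_0=\supp y_0\cup\supp y_1$. Then
\begin{equation}\label{supp}
\supp y=\{(t,x)\in[0,T)\times G;\ \dist(x,S_0)\le t\}.
\end{equation}
In particular, $y=0$ a.s.\ on $(0,T)\times G_0$ if and only if $(y_0,y_1)=0$ on $\{x;\ \dist(x,G_0)<T\}$. Under Condition \ref{c2}, the event $\{y=0\text{ on }(0,T)\times G_0\}$ has probability $0$ or $1$.
\end{theorem}

\begin{remark}
The noise may be arbitrarily small. For instance, the example of \cite{LLZ} becomes observable after adding $\e y\,dB$, for any $\e>0$. The same example shows that the nondegeneracy cannot be dropped. In Theorem \ref{t1} it is needed only outside $G_0$, since a change of $b_2$ in $G_0$ can be moved into $g$.
\end{remark}

\begin{remark}
Let $\cL=\Delta$, and let $G_0$ be a neighborhood of $\{x\in\partial G;\ (x-x_0)\cdot\nu(x)>0\}$, where $\nu$ is the outer normal. Then $T_*\le2\max_{\overline G}|x-x_0|$ by \cite{Li}. So, for nondegenerate noise, Theorem \ref{t1} gives the time asked for in \cite{FLLZ}. On the other hand, our constant is not explicit, and we treat only bounded $b_1$, whereas \cite{FLLZ} allows $b_1\in L^\infty_\F(0,T;L^p(G))$ with $p\ge n$. We do not know whether Theorem \ref{t2} extends to random coefficients.
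\end{remark}

\begin{remark}
Under Condition \ref{c1} the estimate is uniform in the adapted potential. Hence it applies to the difference of two solutions of $dy_t-\cL y\,dt=F(t,x,y)dt+b_2y\,dB$ when $F$ is uniformly Lipschitz in $y$. This gives Lipschitz stability in the corresponding state observation problem under GCC.
\end{remark}

Let us describe the method. With positive probability $B$ is close to $\lambda^2t$. So an invisible solution of \eqref{eq} produces invisible solutions of deterministic equations with the potential $V+\lambda^2c$, where $V$ and $c>0$ are unknown but bounded independently of $\lambda$. These solutions grow exponentially in $\lambda$. Their growth rate obeys a maximum principle, which does not allow them to vanish on one side of a time-like surface.

Several ingredients are classical. The passage from noise to controls is that of the support theorem \cite{SV}, implemented by a transformation of Doss type \cite{Do}. The large potential plays the role of the Fourier variable in \cite{RZ,Ta}, and the regime is akin to the parabolic limit in \cite{LZZ}. Our condition on the weights is a form of H\"ormander's condition \cite{Ho}. The lower bound on the growth is a negative energy argument as in \cite{Le}, and the growth rate is a relaxed limit in the spirit of \cite{BP}.

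The paper is arranged as follows. Sections \ref{s2} and \ref{s3} contain a weighted identity and a Carleman estimate. Section \ref{s4} applies them to deterministic equations with a large potential. In Section \ref{s5} we extract such equations from \eqref{eq}. Theorems \ref{t3}, \ref{t1} and \ref{t2} are proved in Sections \ref{s6}, \ref{s7} and \ref{s8}, respectively. Two auxiliary results are proved in the appendices.

\section{A weighted identity for hyperbolic operators with a large potential}\label{s2}

Let $A(x)$ be a symmetric $C^1$ matrix and let $c(t,x)$ be Lipschitz. Greek indices run from $0$ to $n$, with $\partial_0=\partial_t$, and repeated indices are summed. Put $a^{00}=1$, $a^{0i}=a^{i0}=0$, $a^{ij}=-A^{ij}$, and
$$
Dv=(v_t,\nabla v),\qquad\langle\xi,\eta\rangle=a^{\alpha\beta}\xi_\alpha\eta_\beta,\qquad\Box v=v_{tt}-\dv(A\nabla v).
$$
We write $\Div$ for the space-time divergence. For a smooth function $\Phi$, set
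$$
N=(\Phi_t,-A\nabla\Phi),\qquad Nv=N\cdot Dv,\qquad m=c-\langle D\Phi,D\Phi\rangle.
$$
Then, for $\mu>0$,
\begin{equation}\label{conj}
e^{-\mu\Phi}(\Box-\mu^2c)(e^{\mu\Phi}v)=Pv+\mu(\Div N)v,\qquad Pv:=\Box v+2\mu Nv-\mu^2mv.
\end{equation}
The following identity is of the same type as \cite[Lemma 2.1]{FLLZ}. Here the potential $\mu^2c$ belongs to the principal part.

\begin{lemma}\label{l-id}
For $v\in H^2_{\rm loc}$ and smooth $\sigma$,
\begin{equation}\label{id}
\begin{aligned}
Pv\,(Nv+\sigma v)={}&\Div J+2\mu(Nv)^2+\mathfrak q(Dv)+\mu^2\mathfrak r\,v^2\\
&-v\langle D\sigma,Dv\rangle-\mu\Div(\sigma N)v^2,
\end{aligned}
\end{equation}
where
\begin{align*}
J^\alpha&=(Nv+\sigma v)a^{\alpha\beta}\partial_\beta v-\tfrac12N^\alpha\big(\langle Dv,Dv\rangle+\mu^2mv^2\big)+\mu\sigma N^\alpha v^2,\\
\mathfrak q(\xi)&=-a^{\alpha\beta}(\partial_\alpha N^\gamma)\xi_\beta\xi_\gamma+\tfrac12\partial_\gamma(N^\gamma a^{\alpha\beta})\xi_\alpha\xi_\beta-\sigma\langle\xi,\xi\rangle,\\
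\mathfrak r&=\tfrac12\Div(mN)-\sigma m.
\end{align*}
\end{lemma}

\begin{proof}
By the Leibniz rule,
\begin{align*}
\Box v\,(Nv+\sigma v)&=\partial_\alpha\big((Nv+\sigma v)a^{\alpha\beta}\partial_\beta v-\tfrac12N^\alpha\langle Dv,Dv\rangle\big)+\mathfrak q(Dv)-v\langle D\sigma,Dv\rangle,\\
2\mu Nv\,(Nv+\sigma v)&=2\mu(Nv)^2+\mu\Div(\sigma Nv^2)-\mu\Div(\sigma N)v^2,\\
-\mu^2mv\,(Nv+\sigma v)&=-\tfrac12\mu^2\Div(mNv^2)+\mu^2\mathfrak r\,v^2.
\end{align*}
The sum of these equalities is \eqref{id}.
\end{proof}

For later use we record that
\begin{equation}\label{J0}
J^0=\tfrac12\Phi_t\big(v_t^2+A\nabla v\cdot\nabla v-\mu^2mv^2\big)-v_tA\nabla\Phi\cdot\nabla v+\sigma vv_t+\mu\sigma\Phi_tv^2.
\end{equation}

\section{A Carleman estimate with a time-like weight}\label{s3}

We consider a sequence of operators
$$
\cP_k=\partial_t^2-\dv(A_k(x)\nabla)-\mu_k^2c_k(t,x)-V_k(t,x)
$$
on $[0,R_k]\times B_{R_k}$, where $B_R$ is the Euclidean ball of radius $R$ centered at $0$.

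\begin{condition}\label{c3}
As $k\to\infty$, $\mu_k\to\infty$ and $R_k\to\infty$. On compact sets, the symmetric matrices $A_k$ tend to $I_n$ in $C^1$, and $c_k\to1$ in $W^{1,\infty}$. The functions $V_k$ are uniformly bounded.
\end{condition}

Write $[\xi]=\xi_0^2-\xi_1^2-\dots-\xi_n^2$, and let $\Phi''$ be the space-time Hessian of $\Phi$.

\begin{definition}
A smooth function $\Phi$ is \emph{admissible} on a compact set $E$ if there is $\kappa>0$ such that, at each point of $E$ and with $N=(\Phi_t,-\nabla\Phi)$,
\begin{equation}\label{adm}
\begin{cases}
\Phi_t>|\nabla\Phi|,\\
\Phi''(\xi,\xi)+\kappa[\xi]<0\quad\text{whenever }\xi\ne0\text{ and }D\Phi\cdot\xi=0,\\
\Phi''(N,N)+\kappa(1-[N])<0.
\end{cases}
\end{equation}
\end{definition}

Admissibility persists under small $C^2$ perturbations of $\Phi$ and small enlargements of $E$. It is invariant under translations and under the scaling $\Phi\mapsto r^{-1}\Phi(r\,\cdot)$.

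\begin{theorem}\label{t-car}
Assume Condition \ref{c3}, and let $\Phi$ be admissible on a compact set $E\subset[0,\infty)\times\R^n$. There are $\delta,C>0$ with the following property for all large $k$. Suppose that $w\in C([0,\infty);H^1)\cap C^1([0,\infty);L^2)$ is supported in $E$ and $\cP_kw\in L^2$. Then $v=e^{-\mu_k\Phi}w$ satisfies
\begin{equation}\label{car}
\delta\int_E\big(|Dv|^2+\mu_k^2v^2\big)dxdt-\int_{\R^n}J^0(0,x)dx\le\frac C{\mu_k}\int_Ee^{-2\mu_k\Phi}|\cP_kw|^2dxdt.
\end{equation}
Here $J^0$ is given by \eqref{J0} with $(A,c,\mu)=(A_k,c_k,\mu_k)$ and $\sigma=\frac12(\Phi_{tt}-\Delta\Phi)+\kappa$.
\end{theorem}

\begin{proof}
We write $\mu=\mu_k$. By mollification in $x$ and Friedrichs' lemma, we may assume that $v\in H^2$, after slightly enlarging $E$.

First take $A=I_n$ and $c=1$. Put $\hat\xi=(\xi_0,-\xi_1,\dots,-\xi_n)$. Since $Nm=-2\Phi''(N,N)$, our choice of $\sigma$ gives
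$$
\mathfrak q(\xi)=-\Phi''(\hat\xi,\hat\xi)-\kappa[\hat\xi],\qquad\mathfrak r=-\Phi''(N,N)-\kappa(1-[N]),\qquad N\cdot\xi=D\Phi\cdot\hat\xi.
$$
By \eqref{adm} and compactness, there are $C_1,\delta>0$ such that $\mathfrak q(\xi)+C_1(N\cdot\xi)^2\ge3\delta|\xi|^2$ and $\mathfrak r\ge3\delta$ on $E$. The quantities $N,\mathfrak q,\mathfrak r$ involve at most first derivatives of $A$ and $c$. Hence, for $(A,c)=(A_k,c_k)$ and large $k$,
$$
\mu(Nv)^2+\mathfrak q(Dv)+\mu^2\mathfrak r\,v^2\ge2\delta\big(|Dv|^2+\mu^2v^2\big).
$$
The last two terms in \eqref{id} are bounded by $C\mu^{-1}(|Dv|^2+\mu^2v^2)$. Moreover, by \eqref{conj},
\begin{align*}
Pv\,(Nv+\sigma v)&\le\mu(Nv)^2+C\mu^{-1}|Pv|^2+C\mu v^2\\
&\le\mu(Nv)^2+C\mu^{-1}e^{-2\mu\Phi}|\cP_kw|^2+C\mu v^2.
\end{align*}
Integrating \eqref{id} over $\{t>0\}$ and taking $k$ large, we obtain \eqref{car}.
\end{proof}

\section{A non-vanishing result for deterministic hyperbolic equations}\label{s4}

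We write $x=(x',x_n)$; the variable $x'$ is absent when $n=1$.

\begin{proposition}\label{p-nv}
Assume Condition \ref{c3}. Let $U_k\in C([0,R_k];H^1(B_{R_k}))\cap C^1([0,R_k];L^2(B_{R_k}))$ satisfy
\begin{equation}\label{Uk}
\cP_kU_k=0,\qquad U_k(0)=U_k^0,\qquad\partial_tU_k(0)=U_k^1+\mu_kc_k(0,\cdot)U_k^0,
\end{equation}
where, for some $r_k\to0$,
\begin{equation}\label{data}
|U_k^0|_{H^1(B_{R_k})}+|U_k^1|_{L^2(B_{R_k})}\le\mu_k^{1/4},\qquad|U_k^0|_{L^2(B_{r_k})}\ge\mu_k^{-1/4}.
\end{equation}
Let $0<\nu<1$. Then there is a compact subset of $\{t>0,\ x_n<-\nu t\}$ on which $U_k\not\equiv0$ for infinitely many $k$.
\end{proposition}

\begin{proof}
Suppose not. We write $\mu=\mu_k$ and divide the proof into four steps.

\step1 {\bf The growth rate.} For $p=(t,x)$ with $t\ge0$, define
$$
I(p)=\inf_{r>0}\ \limsup_{k\to\infty}\ \frac1{\mu_k}\log|U_k|_{H^1(B(p,r)\cap\{t>0\})},
$$
with $\log0=-\infty$. This function is upper semicontinuous, and by our assumption
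\begin{equation}\label{I0}
I=-\infty\quad\text{on }\{t>0,\ x_n<-\nu t\}.
\end{equation}

The density $e_k=(\partial_tU_k)^2+A_k\nabla U_k\cdot\nabla U_k+\mu^2U_k^2$ satisfies
$$
\partial_te_k\le2\dv(\partial_tU_k\,A_k\nabla U_k)+\big(\mu(1+c_k)+C\mu^{-1}\big)e_k.
$$
Integrate this over a fixed truncated cone $\{|x|\le R-2t\}$. For large $k$ the lateral flux has the favorable sign. Since $c_k\to1$ and the initial energy is $O(\mu^{5/2})$, Gronwall's inequality gives
\begin{equation}\label{I1}
I(t,x)\le t.
\end{equation}

We shall use the following consequence of the definition, obtained by a finite covering. If $\Phi$ is continuous and $I<\Phi$ on a compact set $F$, then there are $\eta>0$ and a neighborhood $F'$ of $F$ in $\{t\ge0\}$ such that
\begin{equation}\label{small}
\int_{F'}e^{-2\mu\Phi}\big(U_k^2+|DU_k|^2\big)dxdt\le e^{-\eta\mu}\quad\text{for large }k.
\end{equation}

\step2 {\bf A lower bound.} We show that
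\begin{equation}\label{I2}
I(1,0)\ge1.
\end{equation}
Fix $R>0$ and a smooth function $\varphi\ge0$ with $\varphi=0$ near $0$ and $\varphi=3$ on $\partial B_R$. On $E=[0,1]\times\overline B_R$, consider
$$
\Phi(t,x)=t+\e\big(\varphi(x)-t-t^2\big).
$$
As $\e\to0$, we have $D\Phi=(1,0)+O(\e)$, $|\Phi''|\le C_2\e$, $\Phi''(N,N)=-2\e+O(\e^2)$ and $1-[N]=O(\e)$. Also, $[\xi]\le-|\xi|^2/2$ whenever $D\Phi\cdot\xi=0$. Thus, for small $\e$, $\Phi$ is admissible on $E$ with $\kappa=4C_2\e$.

On $[0,1]\times\partial B_R$ we have $\Phi>t\ge I$. Suppose that $I<\Phi$ on $\{1\}\times\overline B_R$ as well. Let $F$ be the union of these two faces. Choose $\chi\in C_0^\infty([0,1)\times B_R)$ equal to $1$ near the origin and on $E\setminus F'$. Apply Theorem \ref{t-car} to $w=\chi U_k$. By \eqref{small}, the right-hand side of \eqref{car} tends to $0$.

At $t=0$, \eqref{Uk} gives
$$
v_t=\mu(c_k-\Phi_t)v+\rho_0,\qquad\nabla v=-\mu v\nabla\Phi+\rho'.
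$$
Here $\rho=(\rho_0,\rho')$ satisfies $|\rho|_{L^2}^2\le C\mu^{1/2}$, by \eqref{data} and $\Phi(0,\cdot)\ge0$. Substitute these expressions into \eqref{J0}. Up to $o(1)$, the coefficient of $\mu^2v^2$ is
\begin{align*}
&\tfrac12\Phi_t\Big((1-\Phi_t)^2+|\nabla\Phi|^2-\big(1-\Phi_t^2+|\nabla\Phi|^2\big)\Big)+(1-\Phi_t)|\nabla\Phi|^2\\
&\qquad=-(1-\Phi_t)\big(\Phi_t^2-|\nabla\Phi|^2\big).
\end{align*}
This is negative, because $\Phi_t(0,\cdot)=1-\e$. The other terms are $O(\mu|v||\rho|+|\rho|^2)$. Near the origin $v(0,\cdot)=U_k^0$. Therefore, for some $\delta'>0$ and large $k$,
$$
-\int J^0(0,x)dx\ge\delta'\mu^2|v(0)|_{L^2}^2-C\mu^{1/2}\ge\delta'\mu^{3/2}-C\mu^{1/2}\to\infty.
$$
This contradicts \eqref{car}. Hence $I(1,x)\ge\Phi(1,x)\ge1-2\e$ for some $x\in\overline B_R$. Letting $\e\to0$ and then $R\to0$, we get \eqref{I2} by upper semicontinuity.

\step3 {\bf A maximum principle.} Let $p\in\{t>0\}$ with $I(p)>-\infty$, and let $\Phi$ be admissible at $p$. We claim that $I-\Phi$ has no local maximum at $p$.

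Otherwise, add to $\Phi$ a constant and a small positive multiple of $|\cdot-p|^2$. We obtain a closed ball $E\subset\{t>0\}$ centered at $p$, on which $\Phi$ is admissible, such that $I(p)=\Phi(p)$ and $I<\Phi$ on $F=\partial E$. Take a cutoff $\chi$ supported in $E$ and equal to $1$ near $p$ and on $E\setminus F'$. Apply \eqref{car} to $\chi U_k$; now there is no term at $t=0$. By \eqref{small}, $e^{-\mu\Phi}(|U_k|+|DU_k|)$ is exponentially small in $L^2$ near $p$. Thus $I(p)<\Phi(p)$, a contradiction.

\step4 {\bf A homogeneous barrier.} Fix $\nu'\in(\nu,1)$, and put
$$
W=\{t>0,\ -\nu't\le x_n\le t/2\},\qquad\psi=(t+x_n)^{3/4}(t-x_n)^{1/4}.
$$
On $W$ we have $\psi_t>|\nabla\psi|$ and, with $N=(\psi_t,-\nabla\psi)$,
$$
\psi''(\xi,\xi)=-\frac3{16}\psi\Big(\frac{\xi_0+\xi_n}{t+x_n}-\frac{\xi_0-\xi_n}{t-x_n}\Big)^2\le0,\qquad\psi''(N,N)=-\frac{3\psi^3}{16(t^2-x_n^2)^2}<0.
$$
Also, $[\xi]<0$ when $\xi\ne0$ and $D\psi\cdot\xi=0$. So every positive multiple of $\psi$ is admissible on each compact subset of $W$, with $\kappa$ small.

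By \eqref{I1} and \eqref{I2}, the number $a=\sup_WI/\psi$ lies in $[1,\infty)$. Set
$$
E=W\cap\{|t-1|\le\tfrac12,\ |x'|\le\tfrac12\},\qquad\Phi=a\psi+\theta\big((t-1)^2+|x'|^2\big),
$$
with $\theta>0$ so small that $\Phi$ is admissible on $E$. We estimate $I-\Phi$ on $\partial E$.
\begin{itemize}
\item If $|t-1|=1/2$ or $|x'|=1/2$, then $I-\Phi\le-\theta/4$.
\item If $x_n=-\nu't$, then $I=-\infty$ by \eqref{I0}.
\item If $x_n=t/2$, then $\psi=(27/16)^{1/4}t$, and \eqref{I1} gives $I-\Phi\le-\frac12\big((27/16)^{1/4}-1\big)$.
\end{itemize}
Hence $I-\Phi\le-\delta_0$ on $\partial E$, where $\delta_0>0$ depends only on $\theta$.

Choose $p_*=(t_*,x_*)\in W$ with $I(p_*)/\psi(p_*)>a-\delta_0/2$. Replace $I$ by
$$
(t,x)\mapsto t_*^{-1}I(t_*t,\ x_*'+t_*x',\ t_*x_n).
$$
This preserves \eqref{I0}, \eqref{I1}, the value of $a$ and the conclusion of Step 3. We may therefore assume that $t_*=1$ and $x_*'=0$. Since $\psi(p_*)<2$, we get $(I-\Phi)(p_*)>-\delta_0$. So $I-\Phi$ attains a finite maximum over $E$ at an interior point. This contradicts Step 3.
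\end{proof}

\section{An auxiliary controlled equation}\label{s5}

Let $\cK$ be the set of pairs $(V,c)$ of deterministic functions on $Q$ such that $|V|\le M$, $|c|\le M$, and $c$ is Lipschitz on $\overline Q$ with constant at most $M$. With the weak-$*$ topology for $V$ and the uniform topology for $c$, it is a compact metrizable space.

For $s\in[0,T)$, $z=(z_0,z_1)\in X$, $H\in L^\infty(s,T)$ and $(V,c)\in\cK$, consider
\begin{equation}\label{sys}
\begin{cases}
u_t=p+Hcu,\\
p_t=\cL u+Vu-Hc_tu-Hc\,(p+Hcu),\\
(u,p)(s)=z,
\end{cases}
\end{equation}
with the Dirichlet condition. Multiplication by a Lipschitz function is bounded on $H^{-1}(G)$. So \eqref{sys} is a bounded perturbation of the free system on $X$, and it has a unique solution $(u,p)\in C([s,T];X)$. We write $u=Y(s,z,H,V,c)$. Eliminating $p$ gives
\begin{equation}\label{dist}
u_{tt}-\cL u=Vu+(Hcu)_t-H(cu)_t.
\end{equation}
The right-hand side does not change when a constant is added to $H$. We shall use three further facts.

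\medskip
(a) Let $H$ be piecewise $C^1$, with jumps $h_i$ at times $t_i$, where we include $t_0=s$ and $h_0=H(s+)$. Let $w$ be the free solution with data $z$ at time $s$, and let $S(t)=(-\cL)^{-1/2}\sin(t\sqrt{-\cL})$. Then
\begin{equation}\label{mild}
u(t)=w(t)+\int_s^tS(t-r)\big((V+H'c)u\big)(r)dr+\sum_{t_i<t}h_iS(t-t_i)(cu)(t_i).
\end{equation}
Thus $H'c$ acts as a potential, and a jump of $H$ adds $h_icu$ to the velocity.

\medskip
(b) Let $y$ solve \eqref{eq} with $f=g=0$, and suppose that $(b_1,b_2)\in\cK$ a.s. The process $b_2y$ is absolutely continuous in $H^{-1}(G)$, so the stochastic integral can be integrated by parts. This shows that $(y,\,y_t-Hb_2y)$ solves \eqref{sys} with $H=B-B(s)$. Hence
\begin{equation}\label{path}
y|_{[s,T]}=Y(s,Z(s),B-B(s),b_1,b_2)\quad\text{a.s.}
\end{equation}
With $s=0$, this formula defines the solution in Theorem \ref{t2} for every continuous path and all data. For that solution, \eqref{path} holds for all $s$ and all paths, by \eqref{dist}.

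\medskip
(c) For $r>0$, let $\cO_r=\{x\in G;\ \dist(x,G_0)<r\}$ and $X^r=\{z\in X;\ z=0\text{ on }\cO_r\}$. For $r\le0$, let $X^r=X$. The free flow over a time $t\in\R$ maps $X^r$ into $X^{r-|t|}$, by finite speed of propagation. Multiplication operators preserve $X^r$. By Picard iteration, the same propagation property holds for \eqref{sys} in both time directions, and for \eqref{eq} with $f=g=0$ in the forward direction. In particular,
\begin{equation}\label{XT}
\text{if \eqref{free} holds in time $T$, then }X^T=\{0\}.
\end{equation}

The next lemma is proved in Appendix A.

\begin{lemma}\label{l-cont}
Let the functions $H,\widetilde H,H_j$ below be uniformly bounded.

{\rm(i)} Uniformly in $(V,c)\in\cK$,
$$
|Y(s,z,H,V,c)-Y(s,z,\widetilde H,V,c)|_{C([s,T];L^2(G))}\le C|z|_X|H-\widetilde H|_{L^1}.
$$

{\rm(ii)} If $z_j\to z$ in $X$, $H_j\to H$ in $L^1$ and $(V_j,c_j)\to(V,c)$ in $\cK$, then $Y(s,z_j,H_j,V_j,c_j)\to Y(s,z,H,V,c)$ in $C([s,T];L^2(G))$.

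{\rm(iii)} The operator $z\mapsto Y(s,z,H,V,c)-w$ is compact from $X$ to $L^2((s,T)\times G)$.
\end{lemma}

To obtain constants that are uniform in the coefficients, we need a class of solutions that is closed under convergence in law.

\begin{definition}
A \emph{relaxed solution} is a random element $(B,V,c,Z)$ of $C([0,T])\times\cK\times C([0,T];X)$, on some probability space, with the following properties. The process $B$ is a Brownian motion, $c\ge1/M$, and $Z(0)$ is deterministic. For every $s\in[0,T)$:

{\rm(i)} the first component $y$ of $Z$ satisfies $y|_{[s,T]}=Y(s,Z(s),B-B(s),V,c)$ a.s.;

{\rm(ii)} $(B(t)-B(s))_{t\in[s,T]}$ is independent of $(Z(s),c(s,\cdot))$.
\end{definition}

By \eqref{path}, under Condition \ref{c1} each solution of \eqref{eq} with $f=g=0$ gives a relaxed solution.

\begin{proposition}\label{p-aux}
Let a relaxed solution satisfy $y=0$ a.s.\ on an open set $D\subset Q$. Let $s\in[0,T)$, and let $\beta\subset G$ be a ball with center $x_0$ such that $\Pb(y(s)\not\equiv0\text{ on }\beta)>0$. Then there is $\gamma\in[1/M,M]$ such that, for every sufficiently small $\e>0$, there is $C_0$ with the following property.

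For each $\lambda>0$ there are $(V,c)\in\cK$ with $c(s,x_0)=\gamma$, and a function $u$ with $(u,u_t)\in C([s+\e,T];X_1)$, such that
\begin{equation}\label{ulam}
\begin{cases}
u_{tt}-\cL u=(V+\lambda^2c/\gamma)u&\text{in }(s+\e,T)\times G,\\
u=0&\text{on }D\cap\{t>s+\e\},\\
u(s+\e)=u^0,\quad u_t(s+\e)=u^1+\lambda\gamma^{-1}c(s+\e,\cdot)u^0,
\end{cases}
\end{equation}
where $|(u^0,u^1)|_{X_1}\le C_0$ and $|u^0|_{L^2(\beta)}\ge1/C_0$.
\end{proposition}

\begin{proof}
Choose a point $(z,c^0)$ in the topological support of the law of $(Z(s),c(s,\cdot))$ with $z_0\not\equiv0$ on $\beta$. Put $\gamma=c^0(x_0)$.

\step1 We show that for every piecewise affine $H$ there is $(V,c)\in\cK$ with $c(s,\cdot)=c^0$ such that
\begin{equation}\label{van}
Y(s,z,H,V,c)=0\quad\text{on }D\cap\{t>s\}.
\end{equation}
Take uniformly bounded continuous functions $H_j\to H$ in $L^1$, with $H_j(s)=0$. By independence and the full support of Wiener measure, the event
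$$
|Z(s)-z|_X+|c(s,\cdot)-c^0|_{C(\overline G)}+\sup_{t\in[s,T]}|B(t)-B(s)-H_j(t)|<1/j
$$
has positive probability. Pick in it a sample point at which property (i) holds and $y=0$ on $D$. Along a subsequence, the corresponding pairs $(V,c)$ converge in $\cK$. Then Lemma \ref{l-cont}(ii) gives \eqref{van}.

\step2 By \eqref{mild}, replacing $H$ by $H+j$ amounts to replacing $z$ by $z+j(0,c^0z_0)$. Apply Step 1 to $H+j$, divide by $j$, and let $j\to\infty$ along a subsequence. By Lemma \ref{l-cont}(ii), the statement of Step 1 remains true with $z$ replaced by $(0,c^0z_0)$, which belongs to $X_1$.

\step3 Apply this with
$$
H=0\ \text{ on }(s,s+\e),\qquad H(t)=\gamma^{-1}\big(\lambda+\lambda^2(t-s-\e)\big)\ \text{ for }t>s+\e.
$$
By \eqref{mild}, the resulting function $u$ has finite energy and satisfies \eqref{ulam}, where $(u^0,u^1)$ is its state just before the time $s+\e$. This state is bounded in $X_1$ independently of $\lambda$. Moreover, $u^0=S(\e)(c^0z_0)+O(\e^3)$ in $L^2(G)$, uniformly in $V$. Since $\e^{-1}S(\e)(c^0z_0)\to c^0z_0$ in $L^2(G)$ and $c^0z_0\not\equiv0$ on $\beta$, the lower bound holds for small $\e$.
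\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s6}

We begin with local unique continuation across time-like surfaces. Only the part of the surface lying in the future is used.

\begin{proposition}\label{p-loc}
Consider a relaxed solution and a point $(s,x_0)\in[0,T)\times G$. Let $\varrho$ be a $C^1$ function such that
$$
\varrho=0,\qquad\varrho_t^2<\sum_{i,j}b^{ij}\varrho_{x_i}\varrho_{x_j}\qquad\text{at }(s,x_0).
$$
If $y=0$ a.s.\ on the intersection $D$ of $\{t>s,\ \varrho<0\}$ with an open neighborhood of $(s,x_0)$, then $(s,x_0)\notin\supp y$.
\end{proposition}

\begin{proof}
Choose a matrix $\Lambda$ such that $\Lambda\Lambda^\top=(b^{ij}(x_0))$ and $\Lambda^\top\nabla\varrho(s,x_0)$ is a positive multiple of the $n$-th basis vector. Then, as $\tau\to0$,
\begin{equation}\label{lin}
\varrho(s+\tau t,x_0+\tau\Lambda x)=\tau\ell(x_n+\nu_0t)+o(\tau)
\end{equation}
locally uniformly, where $\ell>0$ and $|\nu_0|<1$. Fix $\nu\in(|\nu_0|,1)$.

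Suppose that $(s,x_0)\in\supp y$. Put $\tau_k=1/k$ and $\beta_k=B(x_0,\tau_k^2)$, for large $k$. There is $s_k\in[0,T)$ with $|s_k-s|<\tau_k^2$ and $\Pb(y(s_k)\not\equiv0\text{ on }\beta_k)>0$. Apply Proposition \ref{p-aux} at the time $s_k$, with some $\e_k<\tau_k^2$ and a number $\lambda_k$ to be chosen. Call the resulting objects $\gamma_k$, $(V^{(k)},c^{(k)})$ and $u_k$. With $t_k=s_k+\e_k$, set
$$
U_k(t,x)=u_k(t_k+\tau_kt,\ x_0+\tau_k\Lambda x),\qquad\mu_k=\tau_k\lambda_k,\qquad R_k=\tau_k^{-1/2}.
$$
Then \eqref{Uk} holds with
$$
A_k(x)=\Lambda^{-1}\big(b^{ij}(x_0+\tau_k\Lambda x)\big)(\Lambda^\top)^{-1},\qquad c_k(t,x)=\gamma_k^{-1}c^{(k)}(t_k+\tau_kt,\ x_0+\tau_k\Lambda x),
$$
and $|V_k|\le M\tau_k^2$. Since $c^{(k)}(s_k,x_0)=\gamma_k\ge1/M$ and the Lipschitz constant of $c^{(k)}$ is at most $M$, we have $c_k\to1$ in $W^{1,\infty}$ on compact sets. Also $A_k\to I_n$ in $C^1$ on compact sets.

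The constant $C_0$ in Proposition \ref{p-aux} depends on $k$ but not on $\lambda_k$. We can therefore choose $\lambda_k$ so large that $\mu_k\ge k$ and \eqref{data} holds with $r_k=C\tau_k$. Thus Proposition \ref{p-nv} applies. On the other hand, by \eqref{lin} and $t_k-s=o(\tau_k)$, the function $U_k$ vanishes on any given compact subset of $\{t>0,\ x_n<-\nu t\}$ once $k$ is large. This is a contradiction.
\end{proof}

\begin{proposition}\label{p-glob}
For a relaxed solution, let $S_0$ be the support of $Z(0)$. Then
$$
\supp y\supset\{(t,x)\in[0,T)\times G;\ \dist(x,S_0)\le t\}.
$$
\end{proposition}

\begin{proof}
If $y=0$ a.s.\ on $[0,r)\times\beta$ for a ball $\beta$, then \eqref{sys} shows that $Z(0)=0$ on $\beta$. Hence $\{0\}\times S_0\subset\supp y$. Since $\supp y$ is relatively closed, it suffices to consider points $(t_1,x_1)$ with $\dist(x_1,S_0)<t_1<T$.

Choose a smooth curve $\zeta:[0,t_1]\to G$ from a point of $S_0$ to $x_1$, with Riemannian speed less than $1$. For small $r>0$, the tube
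$$
\{(t,x);\ 0\le t\le t_1,\ |x-\zeta(t)|\le r\}
$$
is a compact subset of $[0,T)\times G$. On its lateral boundary, $\varrho=|x-\zeta(t)|^2-r^2$ satisfies $\varrho_t^2<\sum b^{ij}\varrho_{x_i}\varrho_{x_j}$, because $\varrho_t=-\nabla\varrho\cdot\zeta'$.

Let $(s,x_*)$ be a point of $\supp y$ in the tube with $s$ maximal, and suppose that $s<t_1$. If $|x_*-\zeta(s)|=r$, Proposition \ref{p-loc} applies with the above $\varrho$. Otherwise it applies with $\varrho=x_n-x_{*,n}$. In both cases $(s,x_*)\notin\supp y$, which is absurd. Hence $s=t_1$. Letting $r\to0$ gives $(t_1,x_1)\in\supp y$.
\end{proof}

To handle Condition \ref{c2}, we use the following result. Its proof is in Appendix B.

\begin{proposition}\label{p-rough}
Assume Condition \ref{c2} and $f=g=0$, and let $D\subset Q$ be open.

{\rm(i)} Let $\tilde y$ be the solution of \eqref{eq} with the same data and the same $b_1$, but with $b_2$ replaced by $1$. If $y=0$ a.s.\ on $D$, then $\tilde y=0$ a.s.\ on $D$.

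{\rm(ii)} $\Pb(y=0\text{ on }D)\in\{0,1\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t3}]
The inclusion $\subset$ in \eqref{supp} is fact (c) of Section \ref{s5}, applied with small balls in place of $G_0$. Under Condition \ref{c1}, the opposite inclusion is Proposition \ref{p-glob}. Under Condition \ref{c2}, Proposition \ref{p-rough}(i) gives $\supp y\supset\supp\tilde y$, and the pair $(b_1,1)$ satisfies Condition \ref{c1}. This proves \eqref{supp}. The set \eqref{supp} meets $(0,T)\times G_0$ exactly when $S_0$ meets $\cO_T$, which gives the second assertion. The last one is Proposition \ref{p-rough}(ii).
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s7}

The solution of \eqref{eq} with zero initial data is bounded in $L^2_\F(0,T;L^2(G))$ by a constant times the norm of $(f,g)$. By linearity we may assume that $f=g=0$.

\step1 {\bf Compactness of the initial data.} Assume \eqref{free}, and suppose that (i) fails. Then there are solutions $y^j$ with data $z^j$ such that
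\begin{equation}\label{contra}
|z^j|_X=1,\qquad\E|y^j|^2_{L^2((0,T)\times G_0)}\to0.
\end{equation}
Under Condition \ref{c1}, the coefficients $(b_1^j,b_2^j)$ may vary with $j$, while $M$ is fixed. Under Condition \ref{c2}, they are fixed.

Let $w^j$ be the free solution with data $z^j$. Taking expectations removes the stochastic integral:
$$
\E y^j(t)-w^j(t)=\int_0^tS(t-r)\,\E[b_1^jy^j](r)\,dr.
$$
The right-hand side is bounded in $H^1(Q)$, so a subsequence converges in $L^2(Q)$. By \eqref{contra}, $\E y^j\to0$ in $L^2((0,T)\times G_0)$. Hence $w^j$ is a Cauchy sequence in that space. By \eqref{free}, $z^j\to z$ in $X$, and $|z|_X=1$.

\step2 {\bf Passage to the limit.} Under Condition \ref{c2}, the solution with data $z$ vanishes a.s.\ on $(0,T)\times G_0$. Theorem \ref{t3} gives $z\in X^T$, which contradicts \eqref{XT}.

Now assume Condition \ref{c1}. Let $\mathcal U(t)$ be the free group on $X$. Write $Z^j(t)=\mathcal U(t)(z^j+R^j(t))$, where
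$$
R^j(t)=\int_0^t\mathcal U(-r)(0,b_1^jy^j)\,dr+\int_0^t\mathcal U(-r)(0,b_2^jy^j)\,dB(r).
$$
The fourth moments of $|y^j(t)|_{L^2(G)}$ are uniformly bounded. So the Burkholder--Davis--Gundy inequality gives $\E|R^j(t)-R^j(s)|_{X_1}^4\le C|t-s|^2$. The embedding $X_1\subset X$ is compact. By Kolmogorov's criterion, the laws of $Z^j$ are therefore tight in $C([0,T];X)$.

Since $\cK$ is compact, a subsequence of $(B,b_1^j,b_2^j,Z^j)$ converges in law. The limit is a relaxed solution with initial state $z$. Indeed, property (i) defines a closed set by Lemma \ref{l-cont}(ii), and the independence in property (ii) is preserved under convergence in law. By \eqref{contra}, the limit vanishes a.s.\ on $(0,T)\times G_0$. Proposition \ref{p-glob} gives $z\in X^T$, which again contradicts \eqref{XT}. This proves (i).

\step3 {\bf Proof of (ii).} Let $y$ and $w$ be the stochastic and the free solution with data $z$. The energy estimate gives
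$$
\E|y-w|^2_{L^2(Q)}\le C\,\E\int_0^T\big(|b_1w|^2_{H^{-1}(G)}+|b_2w|^2_{H^{-1}(G)}\big)dt.
$$
If $z$ tends weakly to $0$, the right-hand side tends to $0$, by dominated convergence and the compactness of $L^2(G)\subset H^{-1}(G)$. So $K:z\mapsto y-w$ is compact, and \eqref{obs} yields
\begin{equation}\label{weak}
|z|_X\le C\big(|w|_{L^2((0,T)\times G_0)}+|Kz|_{L^2(\Omega\times Q)}\big).
\end{equation}

We conclude by the argument of \cite{BLR}. Fix $T'>T$. For $\theta\ge T$, the space $N_0(\theta)$ of data with $w=0$ on $(0,\theta)\times G_0$ is finite dimensional by \eqref{weak}, and it decreases with $\theta$. Hence $N_0(\theta_1)=N_0(\theta_2)$ for some $T<\theta_1<\theta_2<T'$. This space is invariant under $\mathcal U(t)$ for $0<t<\theta_2-\theta_1$, and hence for all $t$. If it were nontrivial, its complexification would contain an eigenvector of the generator. This would give a Dirichlet eigenfunction of $\cL$ vanishing on $G_0$, contrary to elliptic unique continuation. So $N_0(T')=\{0\}$, and the compact term in \eqref{weak} can be removed in time $T'$. Thus $T_*\le T'$ for every $T'>T$. \qed

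\section{Proofs of Theorem \ref{t2} and Corollary \ref{cor}}\label{s8}

A datum that is invisible along a given path may depend on that whole path. So Theorem \ref{t3} does not apply to it directly. We overcome this with a family of finite dimensional spaces, each of which depends only on the past.

\begin{proof}[Proof of Theorem \ref{t2}]
Fix $T_0\in(T_*,T)$. For a continuous path $B$ and $z\in X$, let $Z=(y,y_t)$ be the pathwise solution. Put
$$
N(\theta)=\{z\in X;\ y=0\text{ on }(0,\theta)\times G_0\}.
$$

\step1 By \eqref{free} in time $T_0$ and Lemma \ref{l-cont}(iii), for each path there is a compact operator $K$ such that
$$
|z|_X\le C\big(|y|_{L^2((0,T_0)\times G_0)}+|Kz|_{L^2(Q)}\big).
$$
Hence $\dim N(T_0)<\infty$, and it suffices to prove that $N(T)=\{0\}$ a.s.

\step2 For $t\in[0,T]$ and $\theta\in[T_0,T]$, define
$$
\cN(t,\theta)=\{z\in N(\theta);\ Z(t)\in X^{\theta-t}\}\subset N(T_0).
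$$
By forward and backward finite speed of propagation, these spaces increase with $t$, decrease with $\theta$, and satisfy
\begin{equation}\label{back}
\cN(t+\delta,\theta+2\delta)\subset\cN(t,\theta)\qquad(\delta>0).
\end{equation}
If $t\ge\theta$, then $\cN(t,\theta)=N(\theta)$. If $t<\theta$, forward propagation shows that
$$
\cN(t,\theta)=\{z\in X;\ y=0\text{ on }(0,t)\times G_0,\ Z(t)\in X^{\theta-t}\}.
$$
In both cases $\cN(t,\theta)$ depends only on $B|_{[0,t]}$.

\step3 We claim that almost surely, for all rational $t\in[0,T)$ and all rational $\theta,\theta'\in(T_0,T)$,
\begin{equation}\label{key}
\cN(t,\theta)\subset N(\theta')\quad\Longrightarrow\quad\cN(t,\theta)\subset\cN(t,\theta').
\end{equation}
This is trivial if $\theta'\le t$, so fix a triple with $\theta'>t$.

Expressing the condition on $Z(t)$ through countably many test functions, we can write $\cN(t,\theta)=\ker R$ for an $\mathcal F_t$-measurable nonnegative operator $R$ on $X$. The orthogonal projection $\Pi$ onto $\cN(t,\theta)$ is the strong limit of $(\mathrm{Id}+lR)^{-1}$ as $l\to\infty$, so it is $\mathcal F_t$-measurable too. Let $\{e_i\}$ be dense in $X$, and let $Z_i$ be the solution with data $\Pi e_i$. Then $Z_i(t)$ is $\mathcal F_t$-measurable, hence independent of $(B(r)-B(t))_{r\ge t}$.

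By Theorem \ref{t3} on the interval $(t,\theta')$, a fixed state outside $X^{\theta'-t}$ at time $t$ produces a solution that vanishes on $(t,\theta')\times G_0$ with probability zero. By \eqref{path} and Fubini's theorem, almost surely and for all $i$,
$$
\Pi e_i\in N(\theta')\quad\Longrightarrow\quad Z_i(t)\in X^{\theta'-t}.
$$
The vectors $\Pi e_i$ span $\cN(t,\theta)$, so \eqref{key} follows.

\step4 Fix a path for which \eqref{key} holds. For $j\ge1$, let
$$
\Theta_j(t)=\sup\{\theta\in[T_0,T];\ \dim\cN(t,\theta)\ge j\},
$$
with $\Theta_j(t)=T_0$ if this set is empty. By Step 2, $\Theta_j$ is nondecreasing, and $\Theta_j(t+\delta)\le\Theta_j(t)+2\delta$. So it is continuous. Moreover $\Theta_j\ge\Theta_{j+1}$, and $\Theta_j\equiv T_0$ for $j>\dim N(T_0)$.

We show that $\Theta_j$ is locally constant on the set where $\Theta_j>\Theta_{j+1}$. Near a point of this set there is a rational $\theta$ with $\Theta_{j+1}<\theta<\Theta_j$. Take $t<t'$ in this neighborhood, with $t$ rational, and a rational $\theta'\in(\theta,\Theta_j(t'))$. Then
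$$
\cN(t,\theta)\subset\cN(t',\theta)\supset\cN(t',\theta').
$$
The first two spaces have dimension $j$, and the third has dimension at least $j$. So all three coincide, and $\cN(t,\theta)\subset N(\theta')$. By \eqref{key}, $\dim\cN(t,\theta')\ge j$, whence $\Theta_j(t)\ge\theta'$. Letting $\theta'\uparrow\Theta_j(t')$ gives $\Theta_j(t)=\Theta_j(t')$. By continuity, $\Theta_j$ is constant in the neighborhood.

If $\Theta_{j+1}$ is constant on $[0,T]$, it follows by continuity and connectedness that $\Theta_j$ is constant as well. By downward induction, $\Theta_1$ is constant. Now $\cN(0,\theta)\subset X^{T_0}=\{0\}$ by \eqref{XT}, so $\Theta_1(T)=\Theta_1(0)=T_0<T$. Therefore $N(T)=\cN(T,T)=\{0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $O(H)z$ be the restriction of $Y(0,z,H,V,1)$ to $(0,T)\times G_0$. For smooth $H$ with $H(0)=0$, this is the observation operator for the potential $V+H'$. By Lemma \ref{l-cont}(i), the property that $O(H)$ is bounded below is stable under small uniform perturbations of $H$. This proves openness.

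By Theorem \ref{t2} with $(b_1,b_2)=(V,1)$, the property holds for some continuous $H$ with $H(0)=0$. Hence it holds for some smooth $H_1$ with $H_1(0)=0$. Given $h\in C^\infty([0,T])$ and $\zeta\in\mathbb C$, let $O_\zeta$ be the observation operator for the potential $V+h+\zeta(H_1'-h)$. The operator $O_{\bar\zeta}^*O_\zeta$ is entire in $\zeta$. It is a compact perturbation of the corresponding operator for the free equation, which is invertible because $T>T_*$. It is itself invertible at $\zeta=1$. By the analytic Fredholm theorem, it is invertible outside a discrete set, and in particular for arbitrarily small real $\zeta$. This proves density.
\end{proof}

\section{Appendix A: Proof of Lemma \ref{l-cont}}

The perturbation of the free generator in \eqref{sys} is bounded on $X$, uniformly on $\cK$. It changes by at most $C|H(t)-\widetilde H(t)|$ in norm when $H$ is replaced by $\widetilde H$. So (i) follows from Gronwall's inequality.

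Every bounded function is an $L^1$ limit of uniformly bounded piecewise affine functions. By (i), it is enough to prove (ii) and (iii) for a fixed piecewise affine $H$, with $H_j=H$. In that case \eqref{mild} shows that $u-w$ is bounded in $L^\infty(s,T;H_0^1(G))\cap W^{1,\infty}(s,T;L^2(G))$ by $C|z|_X$, uniformly on $\cK$. This gives (iii).

It also shows that the solutions $u_j$ in (ii) are relatively compact in $C([s,T];L^2(G))$. Let $u$ be the limit of a subsequence. Then $(V_j+H'c_j)u_j\to(V+H'c)u$ weakly in $L^2((s,T)\times G)$, and $(c_ju_j)(t_i)\to(cu)(t_i)$ in $L^2(G)$. So $u$ satisfies \eqref{mild}. By uniqueness, $u=Y(s,z,H,V,c)$, and the whole sequence converges. \qed

\section{Appendix B: Proof of Proposition \ref{p-rough}}

Let $\cV(t,s)$ be the evolution operator on $X$ of the deterministic equation $u_{tt}-\cL u=b_1u$. Let $Z^{s,z}=(y^{s,z},y^{s,z}_t)$ be the stochastic solution starting from $z$ at time $s$. Then
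\begin{equation}\label{duh}
Z^{s,z}(t)=\cV(t,s)z+\int_s^t\cV(t,r)\big(0,b_2(r)y^{s,z}(r)\big)dB(r).
\end{equation}

\step1 Put $q_s(z)=\E|y^{s,z}|^2_{L^2(D\cap\{t>s\})}\le C|z|_X^2$. The set $\mathcal M_s=\{q_s=0\}$ is a closed subspace of $X$. Since the coefficients are deterministic, the Markov property gives, for $s<s'$,
$$
q_s(z)=\E|y^{s,z}|^2_{L^2(D\cap\{s<t<s'\})}+\E\,q_{s'}\big(Z^{s,z}(s')\big).
$$
This has two consequences.
\begin{itemize}
\item[(1)] If $z\in\mathcal M_s$, then $Z^{s,z}(s')\in\mathcal M_{s'}$ a.s. Taking expectations, $\cV(s',s)z\in\mathcal M_{s'}$.
\item[(2)] If $s_j\downarrow s$, $z^j\in\mathcal M_{s_j}$ and $z^j\to z$, then $z\in\mathcal M_s$. Indeed, $\E\,q_{s_j}(Z^{s,z}(s_j))\le C\,\E|Z^{s,z}(s_j)-z^j|_X^2\to0$.
\end{itemize}

\step2 Let $s$ be a Lebesgue point of $t\mapsto b_2(t)\in L^2(G)$, and let $z=(z_0,z_1)\in\mathcal M_s$. By (1) and \eqref{duh}, the vector
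$$
\frac{\E\big[Z^{s,z}(s')(B(s')-B(s))\big]}{s'-s}=\frac1{s'-s}\int_s^{s'}\cV(s',r)\big(0,b_2(r)\E y^{s,z}(r)\big)dr
$$
belongs to $\mathcal M_{s'}$. Since $b_2$ is bounded, it tends to $(0,b_2(s)z_0)$ as $s'\downarrow s$. By (2),
\begin{equation}\label{kick}
(0,b_2(s)z_0)\in\mathcal M_s.
\end{equation}

Next suppose that $(0,\varphi)\in\mathcal M_s$ with $\varphi\in L^2(G)$. Let $u(t)$ be the first component of $\cV(t,s)(0,\varphi)$, so that $u(t)/(t-s)\to\varphi$ in $L^2(G)$ as $t\downarrow s$. Choose Lebesgue points $s_j\downarrow s$ with $b_2(s_j)\to b_2(s)$ in $L^2(G)$. By (1) and \eqref{kick} at the time $s_j$,
$$
\big(0,\ b_2(s_j)u(s_j)/(s_j-s)\big)\in\mathcal M_{s_j}.
$$
So $(0,b_2(s)\varphi)\in\mathcal M_s$ by (2). By induction, $(0,b_2(s)^lz_0)\in\mathcal M_s$ for every $l\ge1$.

For a.e.\ $s$, the functions $1-\big(1-b_2(s)^2/|b_2|_{L^\infty(Q)}^2\big)^l$ converge boundedly to $1$ a.e.\ in $G$. They are polynomials in $b_2(s)$ without constant term. We conclude that, for a.e.\ $s$,
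\begin{equation}\label{one}
(z_0,z_1)\in\mathcal M_s\quad\Longrightarrow\quad(0,z_0)\in\mathcal M_s.
\end{equation}

\step3 Suppose that $y=0$ a.s.\ on $D$, that is, $(y_0,y_1)\in\mathcal M_0$. The process $(\tilde y,\tilde y_t)$ is the limit of the Picard iterates of \eqref{duh} with $s=0$ and $b_2$ replaced by $1$. By (1) and \eqref{one}, each iterate lies in $\mathcal M_t$ a.s., for every $t$. Hence so does $(\tilde y(t),\tilde y_t(t))$. Since $D$ is open and solutions are continuous in time, the first component of any element of $\mathcal M_t$ vanishes on $\{x;\ (t,x)\in D\}$. This proves (i).

\step4 If $y$ does not vanish a.s.\ on $D$, choose $\varphi\in C_0^\infty(D)$ such that $F=\int_Qy\varphi\,dxdt$ is not a.s.\ zero. It suffices to show that $\Pb(F=0)\in\{0,1\}$. Iterating \eqref{duh} gives the Wiener chaos expansion $F=\sum_kF_k$, with $\E F_k^2\le C^{k+1}/k!$.

Let $\xi_1,\xi_2,\dots$ be the Wiener integrals of an orthonormal basis of $L^2(0,T)$. Fix $i$ and write $F=\sum_lF^{(l)}\mathsf h_l(\xi_i)$. Here the $\mathsf h_l$ are the orthonormal Hermite polynomials, and $F^{(l)}$ depends only on the variables $\xi_j$ with $j\ne i$. For every $R\ge1$,
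$$
\sum_lR^l\,\E|F^{(l)}|^2\le\sum_kR^k\,\E F_k^2<\infty.
$$
Also, $2^{-l}\mathsf h_l$ is bounded on compact subsets of $\mathbb C$, uniformly in $l$. So, for almost all values of the other variables, $F$ is an entire function of $\xi_i$. It therefore vanishes either identically or only on a null set. Up to a null set, the event $\{F=0\}$ thus does not depend on $\xi_i$. This holds for every $i$, and Kolmogorov's zero--one law proves (ii). \qed

\end{document}
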